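\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\relrk}{\mathrm{relrk}}
\newcommand{\imb}{\mathrm{imb}}
\newcommand{\Vars}{\mathrm{Vars}}
\newcommand{\supp}{\mathrm{Supp}}
\newcommand{\Parts}{\mathrm{Parts}}

\title{A Tight Depth-Hierarchy Theorem for Multilinear Circuits\\ up to Logarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much a multilinear circuit must grow when its product-depth is lowered from $\Delta+1$ to $\Delta$.

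Over every field, and for every $\Delta\geq 1$, we give an explicit polynomial that has a syntactically multilinear circuit of product-depth $\Delta+1$ with at most $n$ gates, but needs $n^{\Omega((n/\log n)^{1/\Delta})}$ gates in any multilinear circuit of product-depth $\Delta$. The implied constant is absolute, so the separation is superpolynomial for every $\Delta=o(\log n)$. We prove a matching upper bound for all syntactically multilinear circuits, and for all multilinear circuits over fields with more than $n$ elements. For these circuits, both the bound and the range of depths are optimal.

This improves the theorem of Chillara, Engels, Limaye and Srinivasan (FOCS 2018), which gives $\exp(n^{\Omega(1/\Delta)})$ for $\Delta=o(\log n/\log\log n)$. Their examples have linear-size formulas, and no such example can attain our bound when $2\leq\Delta=o(\log n)$. Our examples are circuits built from shifted dissections of a two-dimensional grid.
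\end{abstract}

\section{Introduction}

An algebraic circuit computes a polynomial from variables and constants by taking linear combinations and products. Its \emph{size} is its number of gates, and its \emph{product-depth} is the largest number of product gates on a path. The distributive law lets us trade the second resource for the first. A \emph{depth-hierarchy theorem} says that this trade is expensive even if only one layer of products is to be saved.

We consider \emph{multilinear} circuits, in which every gate computes a polynomial of degree at most $1$ in each variable. For constant $\Delta$, Raz and Yehudayoff~\cite{RY09} separated product-depths $\Delta+1$ and $\Delta$ superpolynomially. Kayal, Nair and Saha~\cite{KNS} found an exponential separation for $\Delta=1$. Chillara, Engels, Limaye and Srinivasan~\cite{CELS} then constructed, for each $\Delta=o(\log n/\log\log n)$, a multilinear formula of size $O(n)$ and product-depth $\Delta+1$ whose multilinear circuits of product-depth $\Delta$ have size $\exp(n^{\Omega(1/\Delta)})$.

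Two questions remain after their theorem. The first is the true cost of removing a layer from a circuit, which the theorem determines only up to a constant in the second exponent. The second is how far the hierarchy extends. Syntactically multilinear circuits of polynomial size can be brought to product-depth $O(\log n)$~\cite{RY08}, so one would like a separation at every depth $o(\log n)$. Improving the constant in $\exp(n^{\Omega(1/\Delta)})$ cannot achieve this, since such a bound is smaller than $n$ once $\Delta=\omega(\log n/\log\log n)$.

We address both questions. The following is proved as Corollary~\ref{cor:pdepth}.

\begin{theorem}
\label{thm:intro}
Let $\F$ be any field. For all large $n$ and all $\Delta\geq1$, there is an explicit polynomial over $\F$ that has a syntactically multilinear circuit of size at most $n$ and product-depth at most $\Delta+1$, and whose multilinear circuits of product-depth at most $\Delta$ all have size
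\[
n^{\Omega\left((n/\log n)^{1/\Delta}\right)}=\exp\left(\Omega\left(n^{1/\Delta}(\log n)^{1-1/\Delta}\right)\right).
\]
The implied constants are absolute. In particular, the bound is $n^{\omega(1)}$ for every $\Delta=o(\log n)$.
\end{theorem}

Corollary~\ref{cor:depth} is the corresponding statement for depth. The next theorem shows that the exponent is right up to a constant factor.

\begin{theorem}
\label{thm:upper}
Let $n$ be large, and let $C$ be a multilinear circuit over $\F$ with at most $n$ variables, size $s$ and product-depth at most $\Delta+1$. Suppose that
\begin{enumerate}
\item[(i)] $C$ is syntactically multilinear, or
\item[(ii)] $\Delta\leq\log n/\log\log n$, or
\item[(iii)] $|\F|>n$.
\end{enumerate}
Then $C$ has an equivalent multilinear circuit of product-depth at most $\Delta$ and size $(sn)^{O((n/\log n)^{1/\Delta})}$. In case (i) the new circuit is syntactically multilinear.
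\end{theorem}

In cases (i) and (iii), a layer can thus be removed at polynomial cost when $\Delta=\Omega(\log n)$, so the range $\Delta=o(\log n)$ is also best possible. We do not have a matching upper bound when all three conditions fail. Theorem~\ref{thm:intro} needs none of them.

The easy side of Theorem~\ref{thm:intro} is a circuit, whereas in~\cite{CELS} it is a formula. This change is necessary. A layer can be removed from a multilinear formula of size $s$ at cost $s^{O(1)}\exp(s^{1/\Delta})$ (Proposition~\ref{prop:formula}). Hence linear-size formulas fall short of our bound whenever $2\leq\Delta=o(\log n)$, and polynomial-size formulas give no superpolynomial separation at depths $\omega(\log n/\log\log n)$.

\subsection{Related Work}

The closest work is~\cite{CELS}, which is an algebraic counterpart of H\r{a}stad's hierarchy theorem for Boolean circuits~\cite{Has}. We use the same model and the same measure of size. We also keep its general plan: a recursively defined polynomial, a random process under which that polynomial has full rank, and an induction on depth that distinguishes large factors from small ones. The polynomial, the process and the inductive statement are different here.

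The quantity in Theorem~\ref{thm:intro} is familiar from circuits of \emph{unrestricted} depth. Kumar, Oliveira and Saptharishi~\cite{KOS} showed that every syntactically multilinear circuit of polynomial size can be brought to product-depth $\Delta$ with size $n^{O(\Delta(n/\log n)^{1/\Delta})}$. As they point out, the lower bounds of~\cite{RY09} make this tight for constant $\Delta$. The hard polynomial there has no small circuit of any constant depth. Theorem~\ref{thm:intro} shows that this worst case is already attained by a linear-size circuit with just one additional layer of products.

Chillara, Limaye and Srinivasan~\cite{CLS} proved that multilinear formulas of product-depth $\Delta\leq\log n$ for the product of $n$ matrices of dimension $2$ have size $\exp(\Omega(\Delta n^{1/\Delta}))$. For circuits this gives $\exp(\Omega(n^{1/\Delta}))$. Kush and Saraf~\cite{KS22,KS23} proved bounds of the form $n^{\Omega(n^{1/\Delta}/\Delta)}$ for set-multilinear formulas. For circuits, these bounds cease to be superpolynomial around depth $\log n/\log\log n$. Without any multilinearity assumption, Limaye, Srinivasan and Tavenas~\cite{LST} proved a superpolynomial hierarchy theorem for constant depths in characteristic zero.

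Several of our tools are borrowed. The rank of the partial derivative matrix under a random partition is Raz's measure~\cite{Raz09}, which builds on~\cite{NW}. Auxiliary variables that select a full-rank product appear in~\cite{Raz06,RY08,DMPY}, and Dvir, Malod, Perifel and Yehudayoff~\cite{DMPY} fitted the distribution of partitions to the model computing the hard polynomial. Randomly shifted dissections are a standard device in geometric algorithms~\cite{Arora}.

\subsection{Proof Outline}

We construct a polynomial $P$ and a random partition of its main variables into sets $Y$ and $Z$. The coefficient matrix of $P$ with respect to $(Y,Z)$ always has full rank. We show that the expected rank for a small circuit of product-depth $\Delta$ is less than full.

\subsubsection{The Hard Polynomials}

Place a constant number of variables in each cell of a square grid, and fix scales $\ell_1<\cdots<\ell_\Delta$. A rectangle of side about $\ell_j$ can be cut into rectangles of side about $\ell_{j-1}$ in $\ell_j^{\Omega(1)}$ ways, by shifting the cutting lines. Its polynomial is a sum, over these ways, of the product of the polynomials of the pieces. Rectangles at the smallest scale are divided into sets of $O(1)$ variables called \emph{atoms}, each carrying a generic multilinear polynomial. The atoms account for the extra layer of products.

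The polynomial of a rectangle does not depend on the sequence of cuts that produced it. A circuit therefore needs one gate for it, and can afford large sums at every scale while keeping linear size. A formula would pay for the product of the fan-ins of these sums.

\subsubsection{The $\Sigma\Pi\Sigma$ lower bound}

To sample the partition, make the cuts at random and put a random half of each atom in $Y$. A polynomial on a set $S$ of variables can have full rank only if $S$ is split evenly between $Y$ and $Z$. Now consider a product of linear polynomials on disjoint sets. A factor with at least four variables has rank at most $2$, which is less than full. A factor with fewer variables cannot contain a whole atom, so it is split unevenly with constant probability. The expected rank of the product is therefore an exponentially small fraction of full rank.

\subsubsection{Separating $\Delta$ from $\Delta+1$}

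Two further ideas are needed. The first gives the logarithmic factor in the exponent. A set of about $\ell_j^2/2$ variables is too small to fill a rectangle of scale $\ell_j$. In two dimensions it must then have a boundary of length $\Omega(\ell_j)$ in the interiors of these rectangles. The later cuts are unlikely to follow this boundary, so the set typically cuts through many atoms. It is then split evenly with probability only $\ell_j^{-\Omega(1)}$. The parity argument of~\cite{CELS} gains at most a constant factor from each set. We prove that our polynomial gains multiply over any family of disjoint sets.

The second idea avoids any loss in $\Delta$. The usual conversion of a circuit to a formula raises its size $s$ to $s^{O(\Delta)}$, which would erase our bound beyond depth about $\log n/\log\log n$. Instead we induct on \emph{products} of circuits of product-depth $k$, and prove a bound that is exponential in their total number $M$ of variables. If most variables lie in small factors, the first idea applies. Otherwise we expand all the large factors at once. There are $O(M/\ell_k^2)$ of them, and each costs a factor of $s$. The bound at depth $k-1$ is strong enough to pay for this.

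\paragraph{Organization.} Section~\ref{sec:prelims} collects definitions and tools, and Section~\ref{sec:hard} constructs the polynomials and the random partition. In Section~\ref{sec:main} we state the inductive bound (Theorem~\ref{thm:technical}) and derive the hierarchy theorems. Section~\ref{sec:technical} proves the inductive bound. Section~\ref{sec:upper} proves the upper bounds.

\section{Preliminaries}
\label{sec:prelims}

We write $\log$ for the logarithm to base $2$, and $\Vars(f)$ for the set of variables that occur in a polynomial $f$. All implied constants are absolute.

\subsection{Partial derivative matrices and relative rank}

Let $\K$ be a field and let a set $X$ of variables be partitioned as $Y\cup Z$. Take $S\subseteq X$ and a multilinear $f\in\K[S]$. The matrix $M_S(f)$ has a row for each multilinear monomial in $S\cap Y$ and a column for each multilinear monomial in $S\cap Z$. An entry is the coefficient in $f$ of the product of the two monomials. Put
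\[
\relrk_S(f)=\frac{\rank(M_S(f))}{2^{|S|/2}},\qquad \imb(S)=|S\cap Y|-|S\cap Z|.
\]
The following facts are standard~\cite{Raz09,RY09}.

\begin{proposition}
\label{prop:relrk}
Let $f,g\in\K[S]$ and $h\in\K[T]$ be multilinear, where $S\cap T=\emptyset$.
\begin{enumerate}
\item $\relrk_S(f)\leq2^{-|\imb(S)|/2}\leq1$.
\item $\relrk_S(f+g)\leq\relrk_S(f)+\relrk_S(g)$.
\item $\relrk_{S\cup T}(fh)=\relrk_S(f)\cdot\relrk_T(h)$.
\item If $\deg f\leq1$, then $\relrk_S(f)\leq2^{1-|S|/2}$.
\end{enumerate}
\end{proposition}

Indeed, the rank of a matrix is at most its smaller dimension, rank is subadditive, and $M_{S\cup T}(fh)$ is a Kronecker product. In item 4, one row and one column cover the nonzero entries.

\subsection{Multilinear models of computation}

Input gates are labelled by variables or field elements. Sum gates compute arbitrary linear combinations of their children, and fan-in is unbounded. As in~\cite{CELS}, size is the number of gates, including input gates. The \emph{depth} is the largest number of sum and product gates on a path. The \emph{height} of a gate is the product-depth of the subcircuit below it. We often identify a gate with its polynomial.

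A circuit is \emph{multilinear} if all its gates compute multilinear polynomials. Let $\supp(\Phi)$ be the set of variables labelling inputs below a gate $\Phi$. A circuit is \emph{syntactically multilinear} if the children of each product gate have pairwise disjoint supports. The second condition implies the first. Our lower bounds assume only the first.

\subsection{Some structural lemmas}

The \emph{terms} of a sum gate $\Phi$ are the product gates and input gates that reach it through sum gates alone. Any other gate is its own only term. The \emph{factors} of a product gate are its children, and an input gate is its own only factor. If $\Phi$ has height at most $k$, where $k\geq1$, in a circuit of size $s$, then for suitable scalars $c_\Theta$,
\begin{equation}
\label{eq:expand}
\Phi=\sum_{\text{terms }\Theta\text{ of }\Phi}c_\Theta\prod_{\text{factors }\Psi\text{ of }\Theta}\Psi .
\end{equation}
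There are at most $s$ terms, and all factors have height at most $k-1$. We discard terms that compute zero. If the circuit is multilinear, the factors of each remaining term have pairwise disjoint sets $\Vars(\Psi)$, because degrees in a variable add under multiplication.

Let $\mc{C}_0(s)$ be the set of polynomials in $\K[X]$ of degree at most $1$. For $k\geq1$, let $\mc{C}_k(s)$ consist of the sums of at most $s$ products, each a product of members of $\mc{C}_{k-1}(s)$ on pairwise disjoint sets of variables. By induction, these classes contain the constants and are closed under scalar multiples and under setting variables to zero.

\begin{lemma}
\label{lem:structure}
\begin{enumerate}
\item Let $\Lambda$ be a further set of variables and let $\K=\F(\Lambda)$. If $f\in\F[X\cup\Lambda]$ has a multilinear circuit of size $s$ and product-depth at most $k$, then $f\in\mc{C}_k(s)$ as an element of $\K[X]$.
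\item Let $k\geq1$, $f\in\mc{C}_k(s)$ and $\Vars(f)\subseteq S\neq\emptyset$. Then $f$ is a sum of at most $s$ products $\prod_if_i$. For each product there is a partition of $S$ into nonempty sets $S_i$ with $f_i\in\mc{C}_{k-1}(s)$ and $\Vars(f_i)\subseteq S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from (\ref{eq:expand}) by induction on $k$. For item 2, take the defining expression for $f$ and set all variables outside $S$ to zero. This does not change $f$. In each product, assign to every nonconstant factor its own set of variables. For each unused $x\in S$, add a factor $1$ with set $\{x\}$. Finally, absorb the original constant factors into one of the others.
\end{proof}

\subsection{Useful Probabilistic Estimates}

We use the following generalization of H\"older's inequality. Its role is similar to that of the read-$k$ tail bound in~\cite{CELS}.

\begin{theorem}[Finner~\cite{Finner}]
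\label{thm:finner}
Let $\varphi_1,\ldots,\varphi_r$ be nonnegative functions of finitely many independent random variables. If each variable is an argument of at most $k$ of the functions, then $\E[\prod_i\varphi_i]\leq\prod_i\E[\varphi_i^k]^{1/k}$.
\end{theorem}

We also use two elementary facts. A sum of $d$ independent uniform signs takes any given value with probability at most $\binom{d}{\lfloor d/2\rfloor}2^{-d}\leq(d+1)^{-1/2}$. If $D'$ counts the successes in $D$ independent trials, each succeeding with probability at least $1/2$, then $\E[1/(D'+1)]\leq2/(D+1)$.

\section{The Hard polynomials and their partitions}
\label{sec:hard}

\subsection{The Hard polynomials}

\paragraph{The Scales.} Fix $\Delta\geq1$. A sequence $1=\ell_0,\ell_1,\ldots,\ell_\Delta$ of powers of two is \emph{admissible} if
\[
\ell_{j+1}\geq2^{48}\ell_j\quad(0\leq j<\Delta)\qquad\text{and}\qquad\ell_{j+1}\leq\ell_j^2\quad(1\leq j<\Delta).
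\]
Fix such a sequence and let $N=\ell_\Delta$. The lower bound will be exponential in
\begin{equation}
\label{eq:L}
L=\min\left(\{\ell_1^2\}\cup\left\{(\ell_{j+1}/\ell_j)^2\ln\ell_j\ :\ 1\leq j<\Delta\right\}\right).
\end{equation}
For $j\geq1$, let $w_j$ be the largest power of two not exceeding $\ell_j^{1/16}$, and let $q_j=\ell_j/w_j$. Then $q_j$ divides $q_{j+1}$. Also $w_1\geq8$ and $w_{j+1}\geq8w_j$, so for every $i\geq1$,
\begin{equation}
\label{eq:sumw}
\sum_{j\geq i}\frac1{w_j}\leq\frac2{w_i}\leq\frac14 .
\end{equation}

\paragraph{The Variable sets.} The elements of the grid $\Gamma=\{0,\ldots,N-1\}^2$ are called \emph{cells}. Each cell has six variables, of which four are \emph{fixed} and two are \emph{mobile}. Let $X$ be the set of these $6N^2$ variables, and let $X_B$ be the set of variables of the cells in $B\subseteq\Gamma$.

\paragraph{Boxes, options and atoms.} For $1\leq j\leq\Delta$, a \emph{$j$-interval} is a set $\{a,\ldots,b-1\}\subseteq\{0,\ldots,N-1\}$ such that $q_j$ divides $a$ and $b$, and $\ell_j\leq b-a<2\ell_j$. A \emph{$j$-box} is a product of two $j$-intervals. Thus $\Gamma$ is a $\Delta$-box. Each box $B$ has a set of \emph{options}, and each option $o$ divides it into a family $\Parts(B,o)$.

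Suppose first that $j\geq2$. The options of a $j$-box $B$ are $o\in\{0,\ldots,w_{j-1}-1\}$. Cut each of the two sides $\{a,\ldots,b-1\}$ of $B$ between $t-1$ and $t$, for every $t$ with
\[
t\equiv o\cdot q_{j-1}\pmod{\ell_{j-1}},\qquad a+\ell_{j-1}\leq t\leq b-\ell_{j-1}.
\]
The first and last pieces have length in $[\ell_{j-1},2\ell_{j-1})$, the others have length $\ell_{j-1}$, and $a$, $b$ and all the $t$ are multiples of $q_{j-1}$. So the cuts tile $B$ by $(j-1)$-boxes, and these form $\Parts(B,o)$. Two given adjacent cells of $B$ are separated by at most one option.

Now let $B$ be a $1$-box. Put $p=\lfloor\ell_1^{1/4}\rfloor$, and group the cells $(a,b)$ into \emph{patches} according to the value of $(\lfloor a/p\rfloor,\lfloor b/p\rfloor)$. A patch has at most $\ell_1^{1/2}$ cells, and $B$ meets $O(\ell_1^{3/2})$ patches. Label these patches, in lexicographic order, by distinct vectors of $\F_3^r$, with $r$ as small as possible. The options of $B$ are the affine maps $o:\F_3^r\to\F_3$, so there are $O(\ell_1^{3/2})$ of them. The \emph{direction} of a cell of $B$ is the value of $o$ on the label of its patch. For a uniformly random option, every direction is uniform, and any two cells in different patches have independent directions.

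Let $v_0=(0,0)$, $v_1=(1,0)$ and $v_2=(0,1)$. A cell $u\in B$ with direction $d$ sends its two mobile variables to $u+v_d$ if that cell is in $B$, and to itself otherwise. The \emph{atom} of a cell consists of its fixed variables and the mobile variables sent to it. These atoms partition $X_B$ and form $\Parts(B,o)$. An atom has $4$, $6$, $8$ or $10$ variables. A cell receives variables from at most three cells, so over all boxes and options there are at most $8N^2$ distinct atoms.

\paragraph{The Hard polynomial.} Introduce a variable $\lambda_{A,T}$ for each atom $A$ and each $T\subseteq A$. Introduce a variable $\lambda_{B,o}$ for each $j$-box $B$ with $j<\Delta$ and each option $o$ of $B$. Let $\Lambda$ be the set of these variables, and define
\[
Q_A=\sum_{T\subseteq A}\lambda_{A,T}\prod_{x\in T}x,\qquad
Q_B=\sum_o\lambda_{B,o}\prod_{R\in\Parts(B,o)}Q_R,\qquad
P=\prod_{R\in\Parts(\Gamma,0)}Q_R .
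\]
If $\Delta=1$, the option $0$ of $\Gamma$ is the zero map.

\begin{proposition}
\label{prop:circuit}
The polynomial $P\in\F[X\cup\Lambda]$ has a syntactically multilinear circuit of product-depth $\Delta+1$, depth $2\Delta+1$ and size at most $C_0N^2$, where $C_0$ is an absolute constant.
\end{proposition}

\begin{proof}
Follow the definition, computing each $Q_A$ and $Q_B$ once. The gate for an atom has product-depth $1$ and depth $2$. The gate for a $j$-box has product-depth $j+1$ and depth $2j+2$. This gives the two depths.

The support of the gate for a part $R$ consists of the $X$-variables of $R$ and of $\Lambda$-variables attached to $R$ or to boxes and atoms within $R$. So distinct parts in a product have disjoint supports, and these supports avoid the variable $\lambda_{B,o}$ that multiplies them.

The atoms and the variables in $X$ use $O(N^2)$ gates. A $j$-interval has at most $N/q_j$ possible starting points and $w_j$ possible lengths. So there are at most $N^2w_j^4/\ell_j^2\leq N^2\ell_j^{-7/4}$ boxes of level $j$. Each has $O(\ell_j^{3/2})$ options, and each option uses $O(1)$ gates. The total is $O(N^2\sum_j\ell_j^{-1/4})=O(N^2)$.
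\end{proof}

\subsection{The random partition}

We sample a partition $X=Y\cup Z$ in two stages.

\paragraph{The dissection.} Divide $\Gamma$ using option $0$. Every box that is produced chooses a uniformly random option, independently of the others, and is divided accordingly. This continues until $X$ is partitioned into atoms. Let $\mc{B}_j$ be the resulting tiling of $\Gamma$ by $j$-boxes. Given $\mc{B}_j$, where $j<\Delta$, the dissections of its boxes are independent, and the distribution of each depends only on the box.

\paragraph{The colouring.} Independently for each atom of the dissection, put a uniformly random subset of half its variables in $Y$, and the other half in $Z$. We call $Y$ and $Z$ the two \emph{colours}.

\subsection{Properties of the partition}

From now on $\K=\F(\Lambda)$. We regard $P$ as an element of $\K[X]$ and take ranks over $\K$.

\begin{lemma}
\label{lem:fullrank}
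For every outcome of the random partition, $\relrk_X(P)=1$.
\end{lemma}

\begin{proof}
The matrix $M_X(P)$ is square, and its determinant lies in $\F[\Lambda]$. It suffices to find an assignment to $\Lambda$ at which the determinant is nonzero. For each box $B\neq\Gamma$ of the dissection, set $\lambda_{B,o}=1$ for the option it chose. For each atom $A$ of the dissection, match $A\cap Y$ with $A\cap Z$, and set the $\lambda_{A,T}$ so that $Q_A$ becomes $\prod(y+z)$ over the matched pairs. Set all other variables of $\Lambda$ to $0$. Then $P$ becomes $\prod(y+z)$ over a perfect matching of $Y$ with $Z$. Its matrix is a permutation matrix.
\end{proof}

A set $S\subseteq X$ \emph{splits} an atom if it contains some but not all of its variables.

\begin{lemma}
\label{lem:colour}
Let $\gamma=1/200$. Fix a dissection and disjoint sets $S_1,\ldots,S_r\subseteq X$. If $S_i$ splits $D_i$ atoms of the dissection, then over the random colouring,
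\[
\E\Big[\prod_i2^{-|\imb(S_i)|/2}\Big]\leq\prod_i(1+D_i)^{-\gamma}.
\]
\end{lemma}

\begin{proof}
An atom meets at most $10$ of the sets. By Theorem~\ref{thm:finner}, it suffices to show that a set $S$ splitting $D\geq1$ atoms satisfies $\E[2^{-5|\imb(S)|}]\leq(1+D)^{-1/20}$.

In each split atom, mark one variable in $S$ and one outside $S$. The two receive different colours with probability at least $1/2$, independently for different atoms. Let $D'$ be the number of atoms in which they do. Reveal the colours of all unmarked variables. Since every atom is balanced, this determines the colour of each monochromatic marked pair. Each of the other $D'$ pairs is coloured in one of its two ways, uniformly and independently. Thus $\imb(S)$ is now a constant plus a sum of $D'$ independent uniform signs.

Let $\pi=\max_a\Pr[\imb(S)=a]$. Since $\Pr[D'\geq1]\geq1/2$, we have $\pi\leq3/4$. By Jensen's inequality we also have $\pi\leq\E[(D'+1)^{-1/2}]\leq\sqrt{2/(D+1)}$. Hence
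\[
\E[2^{-5|\imb(S)|}]\leq\min\Big\{\pi+\frac{1-\pi}{32},\ 2\pi\Big\}\leq\min\Big\{\frac45,\ \sqrt{\frac8{D+1}}\Big\}\leq(1+D)^{-1/20}.
\]
For the last step, use the first term when $D+1\leq64$ and the second otherwise.
\end{proof}

\section{The Main Result}
\label{sec:main}

\begin{theorem}
\label{thm:main}
Let $P$ be defined from an admissible sequence $\ell_0,\ldots,\ell_\Delta$, and let $L$ be as in (\ref{eq:L}). Over any field, every multilinear circuit of product-depth at most $\Delta$ for $P$ has size $\exp(\Omega(L))$.
\end{theorem}

To obtain the hierarchy theorem, we choose the scales so that all the quantities in (\ref{eq:L}) are large. The ratios $\ell_{j+1}/\ell_j$ have to be greater at the lower levels, where $\ln\ell_j$ is smaller.

\begin{corollary}
\label{cor:pdepth}
Theorem~\ref{thm:intro} holds, and its circuit can be constructed in time polynomial in $n$.
\end{corollary}

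\begin{proof}
Let $\nu$ be the largest integer with $2C_04^\nu\leq n$. If $\Delta>\nu/100$, then $(n/\log n)^{1/\Delta}=O(1)$. In that case the sum of $\lfloor n/2\rfloor$ variables suffices, since any circuit for it has that many input gates.

Assume that $\Delta\leq\nu/100$. Put
\[
\delta_0=\beta+\tfrac12\log\nu,\qquad\delta_j=\beta+\tfrac12\log(\Delta/j)\quad(1\leq j<\Delta),
\]
where the real number $\beta$ is chosen so that $\sum_j\delta_j=\nu$. Since $\prod_{j=1}^{\Delta-1}(\Delta/j)=\Delta^\Delta/\Delta!\leq4^\Delta$,
\begin{equation}
\label{eq:beta}
\beta\geq\frac{\nu-\frac12\log\nu}{\Delta}-1\geq49 .
\end{equation}
Let $a_j=\delta_0+\cdots+\delta_{j-1}$ and $\ell_j=2^{\lceil a_j\rceil}$. The $\delta_j$ are nonincreasing, so for $j\geq1$ we have $a_j\geq j\nu/\Delta$ and $a_{j+1}\leq2a_j$. The latter gives $\ell_{j+1}\leq\ell_j^2$. Also $\ell_{j+1}/\ell_j\geq2^{\delta_j-1}\geq2^{48}$ for $j\geq0$. So the sequence is admissible, with $N=2^\nu$, and the circuit of Proposition~\ref{prop:circuit} has size at most $n/2$. The numbers $4^{\Delta a_j}$ are rationals of polylogarithmic bit length, so the scales, and then the circuit, can be computed in polynomial time.

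We have $\ell_1^2\geq4^\beta\nu$, and for $1\leq j<\Delta$,
\[
(\ell_{j+1}/\ell_j)^2\ln\ell_j\geq4^{\beta-1}\cdot\frac\Delta j\cdot\frac{j\nu}\Delta\cdot\ln2=\Omega(4^\beta\nu).
\]
By (\ref{eq:beta}), $4^\beta\geq(4^\nu/\nu)^{1/\Delta}/4$. As $4^\nu=\Theta(n)$, we get $L=\Omega((n/\log n)^{1/\Delta}\log n)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
With these scales, every product gate has fan-in $O(4^{\delta_0})=O(n^{1/\Delta}\log n)$ and feeds at most one gate. So the circuit has $O(n^{1+1/\Delta}\log n)$ wires, and the separation remains superpolynomial for all $\Delta=o(\log n)$ if size is measured in wires.
\end{remark}

The passage from product-depth to depth follows~\cite{CELS}.

\begin{corollary}
\label{cor:depth}
For all large $n$ and all $d\geq2$, there is an explicit polynomial that has a syntactically multilinear circuit of size at most $n$ and depth at most $d+1$, and whose multilinear circuits of depth at most $d$ have size $n^{\Omega((n/\log n)^{1/\lfloor d/2\rfloor})}$.
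\end{corollary}

\begin{proof}
Let $\Delta=\lfloor d/2\rfloor$, and let $f$ be the polynomial from the previous proof. It has a circuit of depth at most $2\Delta+1$ and size at most $n/2+1$. In any circuit, a wire between two product gates can be replaced by wires from the children of the lower gate. So we may assume that no two product gates are consecutive. A circuit of depth $2\Delta$ then has product-depth at most $\Delta$, and $f$ settles the case of even $d$.

For odd $d$, take $f+x_0$, where $x_0$ is a new variable. This polynomial is irreducible and has a circuit of depth at most $d+1$. Consider a multilinear circuit of depth at most $2\Delta+1$ for it. If the output is a sum gate, the product-depth is at most $\Delta$. If the output is a product gate, one child computes a nonzero scalar multiple of $f+x_0$ in depth at most $2\Delta$. In either case, set $x_0=0$, rescale, and use the lower bound for $f$.
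\end{proof}

Theorem~\ref{thm:main} follows from a statement about products, which is the one we prove by induction. The sets and polynomials in it are fixed before the partition is sampled.

\begin{theorem}
\label{thm:technical}
There is an absolute constant $c>0$ with the following property. Let $1\leq s\leq\exp(cL/8)$ and $0\leq k<\Delta$. Let $S_1,\ldots,S_r\subseteq X$ be disjoint nonempty sets of total size $M$, and let $f_i\in\mc{C}_k(s)$ satisfy $\Vars(f_i)\subseteq S_i$. Then
\[
\E\Big[\prod_{i=1}^r\relrk_{S_i}(f_i)\Big]\leq\exp\left(-\frac{cLM}{\ell_{k+1}^2}\right).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $P$ has a multilinear circuit of product-depth at most $\Delta$ and size $s\leq\exp(cL/8)$. By Lemma~\ref{lem:structure}, $P$ is a sum of at most $s$ products of members of $\mc{C}_{\Delta-1}(s)$, each over a partition of $X$. Apply Theorem~\ref{thm:technical} to each product, with $k=\Delta-1$ and $M=6\ell_\Delta^2$. Lemma~\ref{lem:fullrank} and Proposition~\ref{prop:relrk} give
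\[
1=\E[\relrk_X(P)]\leq s\cdot\exp(-6cL)<1,
\]
a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:technical}}
\label{sec:technical}

We take $c=\min\{\gamma/5,c_2/2\}$, where $\gamma$ is the constant of Lemma~\ref{lem:colour} and $c_2$ is that of Lemma~\ref{lem:small} below. The proof is by induction on $k$. For $k\geq1$, call $S_i$ \emph{small} if $|S_i|\leq\ell_k^2/2$, and \emph{large} otherwise. There are two cases.
\begin{itemize}
\item \textbf{Case 1:} The small sets have total size at least $M/2$.
\item \textbf{Case 2:} The large sets have total size at least $M/2$.
\end{itemize}
Only Case 2 uses the induction hypothesis. In both cases we discard the other sets, which is allowed because relative ranks are at most $1$.

\subsection{The base case of Theorem~\ref{thm:technical}}

Let $k=0$, so that every $f_i$ has degree at most $1$. If $|S_i|\geq4$, then $\relrk_{S_i}(f_i)\leq2^{1-|S_i|/2}\leq2^{-|S_i|/4}$ for every partition. If $|S_i|\leq3$, then $S_i$ splits an atom in every dissection, since atoms have at least four variables. By Proposition~\ref{prop:relrk} and Lemma~\ref{lem:colour}, the expected product over these latter sets is at most $\prod2^{-\gamma}\leq\prod2^{-\gamma|S_i|/3}$. Altogether,
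\[
\E\Big[\prod_i\relrk_{S_i}(f_i)\Big]\leq2^{-\gamma M/3}\leq\exp(-cM)\leq\exp(-cLM/\ell_1^2),
\]
because $L\leq\ell_1^2$.

\subsection{The Inductive Case}

\subsubsection{Case 1}

Here only the sizes of the sets matter.

\begin{lemma}
\label{lem:small}
There is an absolute constant $c_2>0$ with the following property. Let $1\leq k<\Delta$, and let $S_1,\ldots,S_r\subseteq X$ be disjoint sets, each of size at most $\ell_k^2/2$. Then
\[
\E\Big[\prod_i2^{-|\imb(S_i)|/2}\Big]\leq\exp\Big(-c_2\frac{\ln\ell_k}{\ell_k^2}\sum_i|S_i|\Big).
\]
\end{lemma}

By (\ref{eq:L}), $(\ln\ell_k)/\ell_k^2\geq L/\ell_{k+1}^2$. So the lemma, applied to the small sets, together with item 1 of Proposition~\ref{prop:relrk}, gives the bound $\exp(-c_2LM/(2\ell_{k+1}^2))$. This settles Case 1. It remains to prove the lemma, and we write $\ell=\ell_k$ while doing so.

\paragraph{Links.} We define a graph on $X$ whose edges are called \emph{links}. Each link has an \emph{owner}, which is a cell, and a \emph{required direction}. A cell $u$ owns the following links, at most $30$ in all:
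\begin{itemize}
\item every pair of fixed variables of $u$, with required direction $0$;
\item for each $d$ with $u+v_d\in\Gamma$, every pair of a mobile variable of $u$ and a fixed variable of $u+v_d$, with required direction $d$.
\end{itemize}
The twelve variables of two adjacent cells induce a connected subgraph. A link is \emph{inside} a box $B$ if both its variables are in $X_B$. It \emph{crosses} a set $S$ if exactly one of its variables is in $S$.

\begin{claim}
\label{clm:iso}
If $B$ is a $k$-box and $|S|\leq\ell^2/2$, then at least $|S\cap X_B|/(96\ell)$ links inside $B$ cross $S$.
\end{claim}

\begin{proof}
Let $T$ be the set of cells of $B$ that have a variable in $S$. Then $|S\cap X_B|/6\leq|T|\leq|B|/2$. We use the standard canonical-path argument. Join each $u\in T$ to each $u'\in B\setminus T$ by moving along the row of $u$ and then along the column of $u'$. A horizontal grid edge is used only if $u$ is in its row, and a vertical one only if $u'$ is in its column. So each grid edge lies on at most $2\ell|B|$ paths. Every path leaves $T$, and hence at least $|T|\,|B\setminus T|/(2\ell|B|)\geq|T|/(4\ell)$ grid edges join $T$ to $B\setminus T$.

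For each such edge, the twelve variables of its two cells include one in $S$ and one outside $S$. So some link among them crosses $S$. The owner of this link is one of the two cells, so a link arises from at most four grid edges.
\end{proof}

\paragraph{Active links.} A link is \emph{active} if it is inside a box of $\mc{B}_1$ and its owner receives the required direction. The two variables of an active link lie in the same atom.

Consider a link inside a $j$-box $B$, and dissect $B$ at random. The variables of the link belong to equal or adjacent cells. By (\ref{eq:sumw}), for $1\leq i\leq j$,
\begin{equation}
\label{eq:lost}
\Pr[\text{the link is inside no $i$-box of the dissection}]\leq\frac1{w_i}+\cdots+\frac1{w_{j-1}}\leq\frac2{w_i}.
\end{equation}
Taking $i=1$, and using that directions are uniform, we get
\begin{equation}
\label{eq:active}
\Pr[\text{the link is active}]\geq\frac34\cdot\frac13=\frac14 .
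\end{equation}
The next claim strengthens (\ref{eq:active}) to a bound on exponential moments.

\begin{claim}
\label{clm:moment}
There is an absolute constant $c_1>0$ with the following property. Give the links inside a $k$-box $B$ weights in $[0,1]$ with total $t\leq\ell$. Let $W$ be the total weight of the active links in a random dissection of $B$. Then for $0\leq\eta\leq(\ln\ell)/\ell$,
\[
\E[\exp(-\eta W)]\leq\exp(-c_1\eta t).
\]
\end{claim}

\begin{proof}
We first show that
\begin{equation}
\label{eq:tail}
\Pr[W<t/16]\leq2^{15}\ell^{-1/128}\qquad\text{if }t\geq\ell^{3/4}.
\end{equation}
Let $i$ be the largest index in $\{1,\ldots,k\}$ with $\ell_i\leq\ell^{1/4}$, or $i=1$ if there is none. Let $t'$ be the total weight of the links inside the $i$-boxes of the dissection. If $k=1$, then $t'=t$. If $k\geq2$, then $i<k$ and $\ell_i^2\geq\ell_{i+1}>\ell^{1/4}$, so $w_i\geq\ell^{1/128}/2$. By (\ref{eq:lost}) and Markov's inequality applied to $t-t'$, we have $\Pr[t'<t/2]\leq8\ell^{-1/128}$.

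Condition on any choice of the $i$-boxes for which $t'\geq t/2$. By (\ref{eq:active}), the conditional mean of $W$ is at least $t/8$. Moreover, the event that a given link is active is correlated with at most $120\ell^{1/2}$ such events, itself included:
\begin{itemize}
\item If $\ell_i\leq\ell^{1/4}$, then an $i$-box has at most $4\ell^{1/2}$ cells. Links with owners in different $i$-boxes are active independently.
\item Otherwise $i=1$, and whether a link is active now depends only on the direction of its owner. Any two owners in different patches have independent directions, and a patch has at most $\ell^{1/2}$ cells.
\end{itemize}
As the weights are at most $1$, the conditional variance of $W$ is at most $120t\ell^{1/2}$. Chebyshev's inequality bounds the conditional probability of $W<t/16$ by $120\cdot256\,\ell^{1/2}/t\leq30720\,\ell^{-1/4}$. Adding the two error probabilities proves (\ref{eq:tail}).

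Now put $y=\eta t\leq\ln\ell$ and $y_0=4096\ln2$. If $y\geq y_0$, then $t=y/\eta\geq\ell/\ln\ell\geq\ell^{3/4}$, since $\ell\geq2^{48}$. So (\ref{eq:tail}) gives
\[
\E[\exp(-\eta W)]\leq\exp(-y/16)+2^{15}\ell^{-1/128}\leq2^{16}\exp(-y/128)\leq\exp(-y/256).
\]
If $0<y<y_0$, convexity gives $\exp(-\eta W)\leq1-(W/t)(1-\exp(-y))$. Using (\ref{eq:active}) and $1-\exp(-y)\geq y/(1+y)$, we obtain
\[
\E[\exp(-\eta W)]\leq1-\frac y{4(1+y_0)}\leq\exp\Big(-\frac y{4(1+y_0)}\Big).
\]
The case $y=0$ is trivial, so $c_1=1/(4(1+y_0))$ works.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
We prove the bound conditioned on an arbitrary value of $\mc{B}_k$.

For each $i$, define weights $\omega_i$ on links as follows. For every $B\in\mc{B}_k$, spread a total weight of $|S_i\cap X_B|/(96\ell)$ evenly over the links inside $B$ that cross $S_i$. All other links get weight $0$. By Claim~\ref{clm:iso}, $\omega_i\leq1$. A link crosses at most two of the disjoint sets $S_i$, so $\omega=\frac12\sum_i\omega_i$ also takes values in $[0,1]$. The total $\omega$-weight $t_B$ inside $B$ satisfies
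\[
t_B\leq\frac{|X_B|}{192\ell}\leq\frac{24\ell^2}{192\ell}\leq\ell,\qquad\sum_{B\in\mc{B}_k}t_B=\frac{\sum_i|S_i|}{192\ell}.
\]

Complete the dissection. Let $U_i$ be the $\omega_i$-weight of all active links, and let $W_B$ be the $\omega$-weight of the active links inside $B$. Then $\sum_iU_i=2\sum_BW_B$ and $U_i\leq|S_i|/(96\ell)\leq\ell$.

Let $D_i$ be the number of atoms split by $S_i$. An active link that crosses $S_i$ lies in such an atom, and an atom contains at most $\binom{10}2=45$ links. Hence $D_i\geq U_i/45$. By concavity of $\ln(1+x)$ on $[0,\ell]$,
\[
\ln(1+D_i)\geq\ln(1+U_i/45)\geq\frac{U_i}{45}\cdot\frac{\ln\ell}\ell .
\]
Put $\eta=(2\gamma/45)(\ln\ell)/\ell$. We apply Lemma~\ref{lem:colour}, then the last inequality, and then Claim~\ref{clm:moment} to the independent random variables $W_B$:
\[
\E\Big[\prod_i2^{-|\imb(S_i)|/2}\Big]\leq\E\Big[\prod_i(1+D_i)^{-\gamma}\Big]\leq\E\Big[\prod_B\exp(-\eta W_B)\Big]\leq\exp\Big(-c_1\eta\sum_Bt_B\Big).
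\]
This is the required bound, with $c_2=c_1\gamma/4320$.
\end{proof}

\subsubsection{Case 2}

There are at most $2M/\ell_k^2$ large sets. For each large $S_i$, use Lemma~\ref{lem:structure} to write $f_i$ as a sum of at most $s$ products over partitions of $S_i$. Multiplying out expresses the product of these $f_i$ as a sum of at most
\[
s^{2M/\ell_k^2}\leq\exp\left(\frac{cLM}{4\ell_k^2}\right)
\]
summands. Each summand is a product of members of $\mc{C}_{k-1}(s)$ over a partition of the union of the large sets, which has size at least $M/2$. This expression does not depend on the random partition. By the induction hypothesis, each summand has expected relative rank at most $\exp(-cLM/(2\ell_k^2))$. Proposition~\ref{prop:relrk} now gives
\[
\E\Big[\prod_i\relrk_{S_i}(f_i)\Big]\leq\exp\left(\frac{cLM}{4\ell_k^2}-\frac{cLM}{2\ell_k^2}\right)=\exp\left(-\frac{cLM}{4\ell_k^2}\right)\leq\exp\left(-\frac{cLM}{\ell_{k+1}^2}\right),
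\]
since $\ell_{k+1}\geq2\ell_k$. Theorem~\ref{thm:technical} is proved. \qed

\section{Proof of Theorem~\ref{thm:upper}}
\label{sec:upper}

All the constructions in this section use the strategy suggested in the introduction of~\cite{CELS}, of distributing a product over a few well-chosen factors. A small factor loses a layer by induction, and there are few enough large factors to multiply them out. Measuring a gate by its number of variables, which saves the factor $\log n$, follows~\cite{KOS}.

Put $\mu=(n/\log n)^{1/\Delta}\geq1$. We may assume that $\Delta<s$, since otherwise $C$ already has product-depth at most $\Delta$. Each construction adds gates to the circuit, and at the end we delete the gates that do not lead to the new output.

\subsection{Case (i): syntactically multilinear circuits}

Let $m=\lceil\mu\rceil$ and $\tau_k=m^{k-1}\log n$. We proceed in stages $k=2,\ldots,\Delta+1$. Stage $k$ treats every original gate $\Phi$ of height at most $k$ with $|\supp(\Phi)|\leq\tau_k$. It builds a replacement of height at most $k-1$ that computes the same polynomial and has support within $\supp(\Phi)$.

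For $k=2$, write $\Phi$ as a linear combination of at most $2^{\tau_2}=n^m$ monomials. For $k\geq3$, consider a term in (\ref{eq:expand}). Its factors have disjoint supports, so at most $m$ of them have more than $\tau_{k-1}$ variables in their support. Expand each of these by (\ref{eq:expand}) into at most $s$ products of gates of height at most $k-2$. For the other factors, use the replacements from stage $k-1$, which also have height at most $k-2$. Multiplying out gives at most $s^m$ syntactically multilinear products of height at most $k-1$. A single sum gate combines these over all terms.

Each pair $(\Phi,k)$ adds $O(s^{m+1}+n^m)$ gates. Since $\tau_{\Delta+1}\geq n$, the last stage treats the output gate. The total size is $(sn)^{O(\mu)}$.

\subsection{Case (ii): small depth}

Apply Lemma~\ref{lem:structure} recursively, with $\Lambda=\emptyset$. This gives an equivalent syntactically multilinear formula of product-depth at most $\Delta+1$ and size $(sn)^{O(\Delta)}$, in which every gate has at most $\max\{s,n+1\}$ terms. In Case (i), the parameter $s$ entered the cost of a pair $(\Phi,k)$ only as a bound on numbers of terms. So that construction now gives size $(sn)^{O(\Delta+\mu)}$. If $\Delta\leq\log n/\log\log n$, then $\mu\geq(1-o(1))\log n\geq\Delta$, and the size is $(sn)^{O(\mu)}$.

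\subsection{Case (iii): large fields}

By Case (ii) we may assume that $\Delta>\log n/\log\log n$. Then $m=\lceil n^{1/\Delta}\rceil$ is $O(\mu)$. We now measure by degree. Put $\tau_k=m^{k-1}$, and let $H_d(f)$ be the homogeneous part of $f$ of degree $d$. In stage $k=1,\ldots,\Delta+1$, we build a gate of height at most $k-1$ for $H_d(\Phi)$, for each original gate $\Phi$ of height at most $k$ and each $d\leq\min\{\tau_k,n\}$. Stage $1$ is immediate, since $\tau_1=1$.

Let $k\geq2$. By (\ref{eq:expand}), it suffices to treat a term $h_1\cdots h_r$ whose factors have height at most $k-1$ and disjoint sets $\Vars(h_i)$. After constant factors are absorbed into the coefficient, $r\leq n$. Let $g_i=\sum_{d'\leq\tau_{k-1}}H_{d'}(h_i)$, and expand $\prod_i(g_i+(h_i-g_i))$. A summand with at least $m$ factors $h_i-g_i$ has only monomials of degree greater than $m\tau_{k-1}=\tau_k$. So $H_d(h_1\cdots h_r)$ is a linear combination of the polynomials $H_d(f_J)$, where
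\[
f_J=\prod_{i\in J}h_i\prod_{i\notin J}g_i,\qquad|J|<m .
\]
There are at most $(n+1)^m$ such sets $J$. Each $f_J$ is multilinear, so it has degree at most $n$. By interpolation, $H_d(f_J)$ is a linear combination of the polynomials $f_J(\alpha x)$, where $\alpha$ ranges over $n+1$ fixed elements of $\F$.

It remains to compute $f_J(\alpha x)$. Each $g_i(\alpha x)$ is a linear combination of gates from stage $k-1$. It therefore has height at most $k-2$, and its polynomial involves only $\Vars(h_i)$. For $i\in J$, use a copy of $C$ in which the variables outside $\Vars(h_i)$ are set to $0$ and the others are scaled by $\alpha$. At most $s(n+1)$ such copies are needed in the whole construction. Substituting into (\ref{eq:expand}) writes $h_i(\alpha x)$ as a linear combination of at most $s$ multilinear products of gates of this copy. These gates have height at most $k-2$ and involve only $\Vars(h_i)$. Multiplying out expresses $f_J(\alpha x)$ through at most $s^m$ products of height at most $k-1$. They are multilinear because the sets $\Vars(h_i)$ are disjoint.

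The total size is $(sn)^{O(m)}$. Since $\tau_{\Delta+1}\geq n$, the last stage computes all homogeneous parts of the output, and we add them. This proves Theorem~\ref{thm:upper}. \qed

\subsection{Formulas}

Finally, we justify the use of circuits on the easy side of Theorem~\ref{thm:intro}.

\begin{proposition}
\label{prop:formula}
Over any field, a multilinear formula of size $s$ and product-depth at most $\Delta+1$ has an equivalent multilinear circuit of product-depth at most $\Delta$ and size $s^{O(1)}\exp(s^{1/\Delta})$.
\end{proposition}

\begin{proof}
Visit the gates from the root downwards. At a gate $\Phi$, set to $0$ the leaves below it whose variables are not in $\Vars(\Phi)$. This preserves the output and makes the formula syntactically multilinear.

Let $\sigma(\Phi)$ be the number of leaves below $\Phi$, and put $\tau_k=s^{(k-1)/\Delta}$. In stage $k=1,\ldots,\Delta+1$, each gate of height at most $k$ with $\sigma(\Phi)\leq\tau_k$ receives a replacement of height at most $k-1$, with no new variables in its support. For $k=1$ the gate has one leaf, so it has degree at most $1$.

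For $k\geq2$, consider a term $\prod_i\Psi_i$ of $\Phi$. The terms of $\Psi_i$ with at most $\tau_{k-1}$ leaves have replacements of height at most $k-2$, which we gather into one sum gate. At most $\sigma(\Psi_i)/\tau_{k-1}$ terms of $\Psi_i$ remain, each a product of gates of height at most $k-2$. Multiplying out gives at most
\[
\prod_i\Big(1+\frac{\sigma(\Psi_i)}{\tau_{k-1}}\Big)\leq\exp(\tau_k/\tau_{k-1})=\exp(s^{1/\Delta})
\]
products of height at most $k-1$. Summing over terms, gates and stages gives the size bound, and the last stage treats the root.
\end{proof}

\end{document}
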